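\documentclass[leqno,11pt]{article}

\usepackage{amsmath,amssymb,theorem,a4wide}

\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[section]
\newtheorem{cor}[thm]{Corollary.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}}
{\theorembodyfont{\rmfamily}
\newtheorem{rem}[thm]{Remark.}}

\newcommand{\proof}{\noindent {\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill} $\Box$ \vspace{1ex}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
{\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\bar{\mathbb{F}}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
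\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\End}{{\rm End}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\ad}{{\rm ad}}

\numberwithin{equation}{section}

\title{Exceptional fibres in families of motives\\ of type $G_2$, $F_4$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

\subsection*{Background.}
Serre asked in \cite{Serre} 8.8 whether $G_2$ and $E_8$ are motivic Galois groups. The constructions in \cite{DRK}, \cite{Yun} and \cite{DS} have two steps. One first finds a rigid local system on $\PP^1\setminus\{0,1,\infty\}$ with the required monodromy group in the cohomology of a family of varieties. Then one looks for a point $s$ at which the motivic Galois group of the fibre is as large as the monodromy group. Call $s$ {\sl exceptional} if this fails. The second step raises the question
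\begin{quote}
Does such a family have only finitely many exceptional points?
\end{quote}
Andr\'e proved that the exceptional points form a countable set (\cite{Andre} Thm.\ 5.2; see \cite{Terenzi} for mixed motives). For two families of type $G_2$, Dettweiler and Katz (in the appendix to \cite{DRK}) and Dettweiler and Schmidt \cite{DS} give local conditions which produce infinitely many rational points that are not exceptional. By Cadoret and Tamagawa \cite{CT}, only finitely many exceptional points have degree below a given bound.

The Zilber--Pink conjecture for variations of Hodge structure predicts finiteness with no bound on the degree (see \cite{BKU}). The theorems of Baldi, Klingler and Ullmo concern components of positive period dimension, so they say nothing about points on a curve. For families of abelian varieties, results on isolated points such as \cite{DO} depend on isogeny estimates, which are not available for general motives.

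\subsection*{Aim and results of the paper.}
We answer the question positively for all but finitely many of the rigid local systems of type $G_2$ in \cite{DRK}, and likewise for infinite series of rigid local systems of types $F_4$ and $E_8$. The proof does not use rigidity.

Let $X\to S$ be a smooth projective family over a curve, defined over $\Qb$. Let $\cG$ be a simple factor of the local system of monodromy Lie algebras, with stalk $\fg$. A point $s\in S(\CC)$ is exceptional for $\cG$ if the Lie algebra of the motivic Galois group of $X_s$ does not map onto $\fg$ (see Sect.\ \ref{basic}). Throughout, we assume
\begin{center}
(\dag)~ \parbox[t]{12.5cm}{some local monodromy of $\cG$ has a Jordan block of length $\geq 4$ on $\fg$, or $\fg$ is of type $G_2$, $F_4$ or $E_8$ and some local monodromy has infinite order.}
\end{center}
The first result says that exceptional points are close to unramified points, uniformly in the prime (see Thm.\ \ref{thm: ramified} below):

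\medskip
\noindent {\bf Theorem~I.} {\it
Let $t$ be a rational function on $S$. There is a $c>0$ with the following property. For all primes $p\gg0$, all embeddings $\Qb\subset\Qb_p$ and all exceptional points $s$, the value $t(s)$ is congruent modulo $p^c$ to a point of $\PP^1(\QQ_p^{\rm nr})$.}
\medskip

In particular, in the families of \cite{DRK} and \cite{DS} no root of an Eisenstein polynomial of large degree at a large prime is exceptional. The main result is the following (see Thm.\ \ref{thm: finite} below for an explicit condition):

\medskip
\noindent {\bf Theorem~II.} {\it
For each $\fg$ and $\chi$ there is an $m_0$ with the following property. Suppose that $\cG$ extends to a curve of Euler characteristic $\geq-\chi$, and that the eigenvalues of one of its local monodromies generate a group of order $\geq m_0$. Then only finitely many points of $S(\CC)$ are exceptional.}
\medskip

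For Serre's question this gives (see Cor.\ \ref{cor: G2} and Cor.\ \ref{cor: E8} below):

\medskip
\noindent {\bf Corollary.} {\it
All but finitely many of the families $\{M_s\}$ of type $G_2$ in \cite{DRK} have the following property: for all but finitely many complex numbers $s$, the motivic Galois group of $M_s$ is $G_2$, up to a twist by a rank one motive. For each of the types $G_2$, $F_4$ and $E_8$ there is a family over an open subset of $\PP^1$ with a simple factor of this type and without any exceptional point.}
\medskip

These results are unconditional. They do not bound the number or the height of the exceptional points. Nor does Theorem II cover local monodromy of small order: for the order $7$ family of \cite{DS} we only obtain Theorem I (cf.\ Rem.\ \ref{rem: order 7}).

The proof takes place at one large prime $p$. Let $\sigma$ be a lift of Frobenius. The motivic Lie algebra at $s$ is stable under the crystalline Frobenius, so it is compatible with the Hodge filtrations at all the points $s,\sigma s,\sigma^2s,\dots$. If $s$ is exceptional, each new point adds one variable and at least two equations. By the Ax--Schanuel theorem, the resulting system has no solution in which all variables move, unless two Frobenius twists of $\cG$ are related by a correspondence. A local monodromy of large order provides enough unrelated twists. Finally, Theorem I confines the solutions to finitely many affinoids.

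Lifts of Frobenius were used for the Manin--Mumford problem by Raynaud \cite{Raynaud} and Buium \cite{Buium}, where Coleman's theorem on ramified torsion points \cite{Coleman} plays the part of Theorem I. The study of exceptional fibres by $p$-adic parallel transport follows Maulik and Poonen \cite{MP}. From Lawrence and Venkatesh \cite{LV} we take the ideas of exploiting long Frobenius orbits and of applying complex functional transcendence to $p$-adic period maps. The proof of Theorem I starts from Dwork's continuation of solutions by Frobenius.

\section{Families of motives and their Frobenius twists}

\subsection{The basic objects.}\label{basic}
Fix $\Qb\subset\CC$. Motives are motives for motivated cycles \cite{Andre}. Let $f:X\to S$ be a smooth projective morphism to a smooth connected curve over $\Qb$, and fix a degree $w$. For $s\in S(\CC)$ let $\fm_s\subset\End\, H^w(X_s,\QQ)$ be the Lie algebra of the algebraic monodromy group. It is semisimple (\cite{Hodge2} 4.2.9). A {\sl simple factor} is a local subsystem $\cG\subset\fm\otimes\CC$ whose stalks are simple ideals. For example, if a local subsystem of $R^wf_*\CC$ has simple monodromy Lie algebra, then its adjoint local system is a simple factor.

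The motivic Galois group $G_s$ of $H^w(X_s)$ normalizes $\fm_s$. Indeed, after a finite covering the algebraic monodromy group is connected. It is the fixer of its invariants in all tensor constructions, and these invariants form submotives by the theorem of the fixed part (\cite{Hodge2} 4.1.1). Put
\begin{equation*}
\fh_s:={\rm im}\big({\rm Lie}\,G_s\longrightarrow{\rm Der}(\fm_s)=\fm_s\big).
\end{equation*}
Both $\fm_s$ and $\fh_s$ are submotives of $\End\, H^w(X_s)$. Further, $\fh_s$ is the Lie algebra of a reductive group through which the Hodge cocharacter of $\fm_s$ factors. We call $s$ {\sl exceptional} for $\cG$ if the projection $\fh_s\otimes\CC\to\cG_s$ is not onto. By \cite{Andre} Thm.\ 5.2 we have $\fh_s=\fm_s$ outside a countable set. This equality is invariant under $\Aut(\CC/\Qb)$, so all exceptional points are algebraic.

Removing finitely many points of $S$ does not affect our theorems. After doing so, choose a Galois \'etale covering $S'\to S$, with group $\Delta$, over which the algebraic monodromy group is connected and $X$ extends to a projective semistable family over the smooth compactification $\bar S'$ (see \cite{KKMS}). The points of $\bar S'\setminus S'$ are the {\sl cusps}. Let $\mathcal H$ be the relative logarithmic de Rham cohomology in degree $w$, and let $\cM\subset\End\,\mathcal H$ be the canonical extension of $\fm$. The orthogonal projector onto $\cM$ for the trace form respects the connection and the Hodge filtration. Over $\Qb$, the bundle $\cM$ is a sum of flat bundles of simple Lie algebras. Let $\cM_a$, $a\in I$, be the summands of the same type as $\cG$, and let $a_0$ be the index of $\cG$.

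Fix a Chevalley form $\fg$ of this type over $\ZZ$, with adjoint group $G$, a maximal torus and a Borel subgroup. A cocharacter $\mu$ defines a grading $\fg=\bigoplus\fg^k$ and a filtration $\Fil(\mu)$ with steps $\bigoplus_{k\geq i}\fg^k$. For each $a$ there is a dominant $\mu_a$ such that $(\cM_a,\Fil)$ is Zariski locally isomorphic to $(\fg\otimes\mathcal O,\Fil(\mu_a))$ as a filtered Lie algebra. At the cusps this uses the nilpotent orbit theorem \cite{Schmid}; we also use that torsors under a parabolic group on a curve over $\Qb$ are locally trivial. We call such an isomorphism a {\sl frame}.

Cover $S'$ by finitely many affine charts, each with an \'etale coordinate $x$ and frames for all $a$. At each cusp choose frames and a uniformizer $z$ which is an eigenfunction for the stabilizer of the cusp in $\Delta$. All these data spread out over the ring of integers of a number field, with finitely many primes inverted. Constants and the condition $p\gg0$ may depend on these data, but never on an exceptional point.

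\subsection{Reductive subalgebras and filtrations.}
Here we work over an algebraically closed field of characteristic $0$. By a reductive subalgebra $\fh\subset\fg$ we mean the Lie algebra of a connected reductive subgroup $H\subset G$. Let $\Fl_\mu$ be the $\Aut(\fg)$-orbit of $\Fil(\mu)$, and let $Z_\mu(\fh)\subset\Fl_\mu$ be the set of filtrations split by a cocharacter of $H$.

\begin{lem}\label{lem: codim}
Suppose that $\mu$ has at least two distinct positive weights on $\fg$. For every proper reductive subalgebra $\fh$, the set $Z_\mu(\fh)$ is closed of codimension $\geq2$. Further, there is a finite list of proper reductive subalgebras such that every such $\fh$ is conjugate into one of them.
\end{lem}

\proof
A maximal torus of $H$ has only finitely many cocharacters conjugate to $\mu$ under $\Aut(\fg)$. So $Z_\mu(\fh)$ is a finite union of flag varieties of $H$. Consider one of them, and grade $\fg$ by a corresponding cocharacter of $H$. Let $\fq$ be the orthogonal complement of $\fh$ for the Killing form. The codimension is $\dim\fq^{<0}=\dim\fq^{>0}$. Now $\fq+[\fq,\fq]$ is a nonzero ideal, hence equal to $\fg$. If $\dim\fq^{>0}\leq1$, it follows that $\fg$ has at most one positive weight, a contradiction.

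If $H$ has a central torus, then $\fh$ lies in a proper Levi subalgebra. Otherwise $\fh$ is semisimple. Subalgebras of either kind form finitely many conjugacy classes.
\Endproof

\subsection{The Frobenius structure.}
Let $p\gg0$ and fix an embedding $\Qb\subset\CC_p$. Let $v$ be the valuation with $v(p)=1$, let $W=W(\Fb)$, and let $\sigma$ be a continuous automorphism of $\CC_p$ extending the Frobenius of $W$.

Each residue disc of $\bar S'$ gets a centre and a coordinate $z$. If it contains a cusp, these are the cusp and its uniformizer. Otherwise the centre is any $W$-point, and $z$ is the coordinate $x$ of a chart minus its value there. Write $\nabla=d+\Omega_a$ in the frame of $\cM_a$. Let $N_a$ be the residue at the centre; it is nilpotent, and zero unless the centre is a cusp. Let $Y_a\in G(W[\frac1p][[z]])$ be the unique solution of
\begin{equation*}
dY_a+\Omega_aY_a=Y_aN_a\,\frac{dz}{z},\qquad Y_a(0)=1 .
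\end{equation*}
Thus $Y_a\exp(-N_a\log z)$ is a fundamental solution. In any fixed representation, the $k$th coefficient of $Y_a$ is obtained from the earlier ones by inverting $k+\ad N_a$. Hence $Y_a$ is integral modulo $z^p$, and the $k$th coefficients of $Y_a^{\pm1}$ have valuation
\begin{equation}\label{eq: growth}
\geq-b_0\,v(k!)\geq-b_0k/(p-1),
\end{equation}
where $b_0$ depends only on the representation.

\begin{prop}\label{prop: frobenius}
There is a permutation $a\mapsto a'$ of $I$ with the following properties. For each local lift $F$ of Frobenius, respecting the cusps, there are horizontal isomorphisms of Lie algebras $\Phi_a:F^*\cM_{a'}[\frac1p]\to\cM_a[\frac1p]$. They commute with $\Delta$, and a change of lift changes them by parallel transport. On a residue disc, with $F(z)=z^p$:
\begin{enumerate}
\item[{\rm(i)}] $\Phi_a=A_a\,\mu_{a'}(p)$ with $A_a\in\Aut(\fg)(W[[z]])$.
\item[{\rm(ii)}] $Y_a(z)\Phi_a(0)=\Phi_a(z)Y_{a'}^\sigma(z^p)$ and $N_a\Phi_a(0)=p\,\Phi_a(0)N_{a'}^\sigma$. The series $Y_a$ converges on the whole disc.
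\item[{\rm(iii)}] Let $s\in S'(\Qb)$ lie in the disc, and let $\fh_{a,s}$ be the projection to $\cM_{a,s}$ of the de Rham realization of $\fh_s$. Then $\fk_a:=Y_a(s)^{-1}\fh_{a,s}$ is defined over $W[\frac1p]$, is stable under $\ad N_a$, and satisfies $\fk_a=\Phi_a(0)\,\sigma(\fk_{a'})$.
\end{enumerate}
\end{prop}

\proof
We use two facts from $p$-adic Hodge theory.

First, for $p\gg0$ the logarithmic $F$-crystal $\mathcal H$ is strongly divisible: its Frobenius maps $F^*\sum_ip^{-i}\Fil^i$ isomorphically onto $\mathcal H$ (\cite{Faltings} Thm.\ 6.2). This property passes to $\End\,\mathcal H$.

Second, $H^w(X_s,\QQ_p)$ is semistable, and its $(\varphi,N)$-module is the Hyodo--Kato cohomology of the reduction (\cite{Tsuji}, \cite{Beilinson}). This is the fibre of $\mathcal H[\frac1p]$ at the centre, with $\varphi$ induced by the Frobenius of $\mathcal H$ and with $N$ a nonzero multiple of the residue. The Hyodo--Kato isomorphism \cite{HK} is parallel transport to $s$, so it has the form $Y(s)\exp(uN)$ for a scalar $u$, with $Y$ defined for $\mathcal H$ as above. The comparison isomorphism respects cycle classes and cup products, hence motivated cycles. It follows that $Y(s)^{-1}$ carries the de Rham realization of any submotive of $\End\,H^w(X_s)$ to a subspace defined over $W[\frac1p]$ and stable under $\varphi$ and $N$.

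Applied to $\fm_s$, the second fact shows that $\cM[\frac1p]$ is stable under Frobenius at the centres, hence everywhere by horizontality. So is its orthogonal complement. Thus $\cM$ is strongly divisible, and Frobenius permutes its simple summands. This gives the $\Phi_a$ and (i). They commute with $\Delta$ over $S'$, because there the crystal is pulled back from $S$, and hence also at the cusps. Applied to $\fh_s$, the second fact gives (iii).

The identities in (ii) follow from horizontality and the uniqueness of $Y_a$. By (\ref{eq: growth}) the $Y_a$ have positive radius of convergence, and the first identity replaces a common radius by its $p$th root.
\Endproof

Put $a_{j+1}:=a_j'$ and $\mu_j:=\mu_{a_j}$. The $j$th {\sl Frobenius twist} $\cM^{(j)}$ is the conjugate of $\cM_{a_j}$ by $\sigma^j$, a flat bundle on $\sigma^j\bar S'$. It is a simple summand for the conjugate family $\sigma^jX$. We write $Y^{(j)},N^{(j)},\Phi^{(j)},A^{(j)}$ for the conjugates by $\sigma^j$ of $Y_{a_j},N_{a_j},\Phi_{a_j},A_{a_j}$, and we set
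\begin{equation*}
\Theta_j:=\Phi^{(0)}(0)\cdots\Phi^{(j-1)}(0)\in\Aut(\fg)(W[\tfrac1p]).
\end{equation*}

\begin{cor}\label{cor: equations}
Let $s\in S'(\Qb)$ be exceptional for $\cG$. There is a proper reductive subalgebra $\fk\subset\fg$, defined over $W[\frac1p]$ and stable under $\ad N^{(0)}$, such that
\begin{equation*}
\Theta_j\,Y^{(j)}(\sigma^js)^{-1}\,\Fil(\mu_j)\in Z_{\mu_j}(\fk)\qquad\text{for all }j\geq0 .
\end{equation*}
\end{cor}

\proof
Take $\fk=\fk_{a_0}$. The Hodge filtration of $\cM_{a_j,s}$ lies in $Z_{\mu_j}(\fh_{a_j,s})$. Apply $Y_{a_j}(s)^{-1}$, then $\sigma^j$, then $\Theta_j$, and note that $\Theta_j\sigma^j(\fk_{a_j})=\fk$ by (iii).
\Endproof

\begin{lem}\label{lem: twists}
The bundle $\cM^{(j)}$ descends to a local system $\cG^{(j)}$ on $\sigma^jS$. At corresponding punctures, the local monodromies of $\cG^{(j)}$ and $\cG$ have unipotent parts of the same Jordan type, and $\lambda\mapsto\lambda^{p^j}$ is a bijection from the eigenvalues of the first to those of the second. The eigenvalues have order prime to $p$. Every $\mu_j$ has at least two distinct positive weights on $\fg$.
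\end{lem}

\proof
The group $\Delta$ fixes $a_0$, hence every $a_j$, which gives the descent. Let $\delta$ generate the stabilizer of a cusp and multiply $z$ by $\zeta$, a root of unity of order $e$ prime to $p$. If $\delta$ has eigenvalues $\zeta^k$ on the fibre of $\cM_{a_j}$, the descended connection has exponents $-k/e$ modulo $\ZZ$. The $\sigma$-linear map $\Phi_{a_j}(0)\sigma$ commutes with $\delta$. So the exponents for $a_j$ are $p$ times those for $a_{j+1}$. Rational exponents do not change under conjugation by $\sigma^j$. This proves the claim on eigenvalues, and the claim on unipotent parts follows from (ii).

The logarithm $N$ of a unipotent local monodromy has type $(-1,-1)$ in the limit mixed Hodge structure \cite{Schmid}. So if $(\ad N)^k\neq0$, then $\mu_j$ has at least $k+1$ distinct weights on $\fg$. The weights are symmetric about $0$, which settles the first case of (\dag). In the second case we get $\mu_j\neq0$. This suffices, since no proper parabolic subalgebra of $G_2$, $F_4$ or $E_8$ has abelian nilradical.
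\Endproof

\section{Specializations at ramified points}

In this section we prove:

\begin{thm}\label{thm: ramified}
There is a rational number $c$ with $0<c<1$ such that for all $p\gg0$ and all embeddings $\Qb\subset\CC_p$, every exceptional $s\in S'(\Qb)$ satisfies $v(z(s))\geq c$. Here $z$ is the coordinate of the residue disc of $s$.
\end{thm}

Theorem I follows, because $t:\bar S'\to\PP^1$ extends to the integral models for $p\gg0$ and the centres are $W$-points.

\subsection{A multiplicity estimate.}
Let $\mathcal B$ be the flag variety of $G$ and $r=\dim\mathcal B$. Let $u_0\in\Lambda^r\fg$ generate the top exterior power of the nilradical of the Borel subalgebra. It generates an irreducible representation $U$ of highest weight $2\rho$, which is stable under $\Aut(\fg)$. We give $U$ the lattice induced from $\Lambda^r\fg$ and view $\mathcal B$ inside $\PP(U)$. Let $R_D$ be the image of the integral forms of degree $D$ on $U$ in the homogeneous coordinate ring of $\mathcal B$. It is a lattice in an irreducible representation of dimension $(2D+1)^r$.

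\begin{lem}\label{lem: multiplicity}
For every $D$ there is an integer $L(D)\geq1$ with the following property. For $p\gg0$, every residue disc, every $a$ and every nonzero $P\in R_D\otimes\Fb$, the element $P(Y_a(z)^{-1}u_0)$ of $\Fb[z]/(z^p)$ has order at most $L(D)$.
\end{lem}

\proof
Write this element as $\ell_0(Y_aP)$, where $\ell_0$ is evaluation at $u_0$. Put $d={\rm rk}\,R_D$.

Consider first a chart of $S'$. Repeated differentiation gives linear forms $\ell_i$ on $R_D$, with coefficients regular on the chart, such that $(d/dz)^i\ell_0(Y_aP)=\ell_i(Y_aP)$. The connection on $R_D$ is irreducible, because the monodromy is dense in $G$. So $\varpi=\det(\ell_0,\dots,\ell_{d-1})$ is a nonzero function. For $p\gg0$, its reduction has order at most some fixed $L_1$ at every point of the chart. Let $p>L_1+d$. If $\ell_0(Y_aP)$ had order $\geq L_1+d$, then all $\ell_i(Y_aP)$ with $i<d$ would have order $>L_1$. By Cramer's rule, so would $\varpi\cdot Y_aP$. This is false, since $Y_aP$ has order $0$.

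There remain the finitely many cusps. At a cusp, $Y_a$ has coefficients in a number field and does not depend on $p$. It suffices to show that $P\mapsto P(Y_a^{-1}u_0)$ is injective in characteristic $0$, since a nonzero minor of this map stays nonzero modulo $p\gg0$. Let $\mathbf Y=Y_a\exp(-N_a\log z)$. Then
\begin{equation*}
P(Y_a^{-1}u_0)=P\big(\exp(-N_a\log z)\,\mathbf Y^{-1}u_0\big)
\end{equation*}
is a polynomial in $\log z$ over the Picard--Vessiot field of $\mathbf Y$. The function $\log z$ is transcendental over this field, since $G$ has no quotient $\mathbb G_{\rm a}$. If the polynomial vanishes, so does its constant term $P(\mathbf Y^{-1}u_0)$. Then $P=0$ by irreducibility.
\Endproof

\subsection{Iteration of Frobenius.}
For $k\geq1$, Prop.\ \ref{prop: frobenius} gives the factorization
\begin{equation}\label{eq: factor}
Y^{(0)}(z)=E_k(z)\;T_k(z^{p^k})\;\mu_k(p)\Theta_k^{-1},
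\end{equation}
where
\begin{align*}
E_k(z)&:=A^{(0)}(z)\,\mu_1(p)\,A^{(1)}(z^p)\cdots\mu_{k-1}(p)\,A^{(k-1)}(z^{p^{k-1}}),\\
T_k(y)&:=\mu_k(p)\,Y^{(k)}(y)\,\mu_k(p)^{-1}.
\end{align*}
As $\mu_j$ is dominant, the operator $\pi_j:=p^{\langle2\rho,\mu_j\rangle}\mu_j(p)^{-1}$ on $U$ is integral. It fixes $u_0$ and preserves the cone over $\mathcal B$, so it acts on $R_D$. The vector
\begin{equation*}
\xi_k(z):=A^{(k-1)}(z^{p^{k-1}})^{-1}\,\pi_{k-1}\cdots\pi_1\,A^{(0)}(z)^{-1}u_0\ \in\ U\otimes W[[z]]
\end{equation*}
is a power of $p$ times $E_k(z)^{-1}u_0$.

\begin{lem}\label{lem: iterate}
Fix $D$ and let $p\gg0$. For every $k\geq1$ and every nonzero $P\in R_D\otimes\Fb$, the series $P(\xi_k(z))\in\Fb[[z]]$ has order at most $2L(D)p^{k-1}$.
\end{lem}

\proof
Put $L=L(D)<p$. By Prop.\ \ref{prop: frobenius} (i) and (ii) we have $A^{(j)}(z)\equiv Y^{(j)}(z)A^{(j)}(0)$ modulo $z^p$. So Lem.\ \ref{lem: multiplicity} also holds with $A^{(j)}$ in place of $Y_a$. Define elements of $R_D\otimes\Fb[[z]]$ by
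\begin{equation*}
Q_{k-1}(z;u)=P\big(A^{(k-1)}(z)^{-1}u\big),\qquad
Q_j(z;u)=Q_{j+1}\big(z^p;\pi_{j+1}A^{(j)}(z)^{-1}u\big),
\end{equation*}
and let $o_j$ be the order of $Q_j(z;u_0)$. Then $o_{k-1}\leq L$, and we have to bound $o_0$.

Since $\pi_{j+1}u_0=u_0$, we can write $Q_{j+1}(z;\pi_{j+1}u)=z^e(P_0(u)+zP_1(u)+\cdots)$ with $P_0\neq0$ in $R_D\otimes\Fb$ and $e\leq o_{j+1}$. Hence
\begin{equation*}
Q_j(z;u_0)=z^{pe}\big(P_0(A^{(j)}(z)^{-1}u_0)+O(z^p)\big).
\end{equation*}
It follows that $o_j\leq p\,o_{j+1}+L$, so $o_0\leq L(1+p+\dots+p^{k-1})\leq2Lp^{k-1}$.
\Endproof

\noindent{\bf Proof of Thm.\ \ref{thm: ramified}:}
We first choose the constants. By (\ref{eq: growth}) there is a $b\geq1$, independent of $p$ and $k$, such that the $i$th coefficients of $T_k^{\pm1}$ on $U$ have valuation $\geq-b-bi/(p-1)$. By Lem.\ \ref{lem: codim} and Lem.\ \ref{lem: twists} there is a $\kappa$ such that, for every proper reductive $\fk$, the preimage of $Z_{\mu_0}(\fk)$ in $\mathcal B$ has Hilbert function at most $\kappa D^{r-2}$ for $D\geq1$. For each $l\geq1$ choose $D_l$ with
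\begin{equation}\label{eq: count}
\kappa\,l\,D_l^{\,r-1}<(2D_l+1)^r,
\end{equation}
and put $c_l:=1/(2L(D_l))$. Set $c:=c_1$ and $l':=\lceil(4b+2)/c\rceil$. Take $p$ so large that Lem.\ \ref{lem: iterate} holds for $D_1$ and $D_{l'}$, that $b/(p-1)\leq c/2$, and that $p\,c_{l'}\geq4b+2$.

Suppose that $s$ is exceptional and $0<v(z(s))<c$. Choose $k\geq1$ such that $\nu:=p^{k-1}v(z(s))$ satisfies $\nu<c\leq p\nu$. Put $y:=z(s)^{p^k}$, so that $v(y)=p\nu$. Let $l=l'$ if $\nu<c_{l'}$, and let $l=1$ otherwise. In both cases
\begin{equation}\label{eq: choice}
\nu<c_l\qquad\text{and}\qquad l\,v(y)\geq4b+2 .
\end{equation}

Take $\fk$ from Cor.\ \ref{cor: equations}, and let $Z\subset\mathcal B$ be the translate by $\mu_k(p)\Theta_k^{-1}$ of the preimage of $Z_{\mu_0}(\fk)$. It is defined over $W[\frac1p]$. By Cor.\ \ref{cor: equations} for $j=0$ and by (\ref{eq: factor}), we have $\xi_k(s)=T_k(y)u$ for a vector $u$ in the cone over $Z$. The $i$th terms of $T_k(y)^{\pm1}$ have valuation $\geq-b+iv(y)/2$. As $\xi_k(s)$ is integral, this gives $v(u)\geq-b$. Let $T$ be the sum of the terms of degree $<l$ in $T_k$. Then (\ref{eq: choice}) gives
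\begin{equation}\label{eq: close}
\xi_k(s)\equiv T(y)u\mod p .
\end{equation}

Consider the forms $P$ of degree $D_l$ on $U\otimes W$ such that $P\circ T(\eta)$ vanishes on $Z$ identically in a variable $\eta$. This imposes at most $lD_l\cdot\kappa D_l^{\,r-2}$ linear conditions over $W[\frac1p]$. By (\ref{eq: count}), these forms make up a saturated submodule of corank less than ${\rm rk}\,R_{D_l}$. So one of them, say $P$, has nonzero image in $R_{D_l}\otimes\Fb$.

By (\ref{eq: close}) we have $v(P(\xi_k(s)))\geq1$. On the other hand $P(\xi_k(z))$ lies in $W[[z]]$, and by Lem.\ \ref{lem: iterate} the order $o$ of its reduction satisfies $o\cdot v(z(s))\leq2L(D_l)\nu<1$. Hence $v(P(\xi_k(s)))=o\cdot v(z(s))<1$, a contradiction.
\Endproof

\section{Finiteness of the exceptional locus}

Put $n:=\dim\fg$, and for an integer $\chi\geq1$ put $\beta:=42\chi(2\chi+4)+1$. In this section we prove:

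\begin{thm}\label{thm: finite}
Suppose that $\cG$ extends to a smooth curve $S_0\supset S$ of Euler characteristic $\geq-\chi$. Suppose that the eigenvalues of one of its local monodromies generate a group of order $m$, and that $(\ZZ/m)^\times$ has an element of order $\geq n\beta\cdot n!$. Then only finitely many points of $S(\CC)$ are exceptional for $\cG$.
\end{thm}

Theorem II follows, because the exponent of $(\ZZ/m)^\times$ tends to infinity with $m$.

\subsection{Isogenies of local systems.}
Consider local systems of Lie algebras with stalk $\fg$ on smooth complex curves. We assume that the algebraic monodromy group contains $G$, and that the local system underlies a polarizable complex variation of Hodge structure, compatible with the bracket, whose cocharacter $\mu$ has two distinct positive weights. Call two of them {\sl isogenous} if they become isomorphic after pullback along non constant maps from a third curve.

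\begin{lem}\label{lem: isogeny}
Consider the members of one isogeny class that live on curves of Euler characteristic $\geq-\chi$. Their local monodromies lie in at most $\beta$ conjugacy classes of $\Aut(\fg)$.
\end{lem}

\proof
Take a member on a curve $C$, with monodromy group $\Gamma$. Its period map sends the universal covering $\tilde C$ to a component $\Fl$ of $\Fl_\mu$, which has dimension $\geq2$. The irreducible germs of analytic curves in $\Fl$ form a one-dimensional complex manifold, with their normalizations as charts. Let $\tilde{\mathcal Y}$ be the connected component containing the germs of the period map, and let $\Lambda\supset\Gamma$ be its stabilizer in $\Aut(\fg)$.

On an irreducible local system the Hodge filtration is unique up to shift (\cite{Finitude} Prop.\ 1.13), and the bracket fixes the shift. So $(\tilde{\mathcal Y},\Lambda)$ depends, up to $\Aut(\fg)$, only on the isogeny class.

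The Zariski closure of the image of $\tilde{\mathcal Y}$ is stable under $\Gamma$, hence equal to $\Fl$. Therefore $\Lambda$ acts faithfully and $\tilde{\mathcal Y}$ is not compact. It is not $\CC$ or $\CC^\times$ either, since $\Lambda$ is not solvable. Thus $\tilde{\mathcal Y}$ is hyperbolic.

We claim that $\Lambda$ is discrete in $\Aut(\tilde{\mathcal Y})$. Suppose that elements $g_i\neq1$ tend to the identity there. In the anticanonical embedding of $\Fl$ the image of $\tilde{\mathcal Y}$ contains a projective frame, so $g_i\to1$ in $\Aut(\fg)$. A limit point of $\log g_i/\|\log g_i\|$ is a nonzero element of $\fg$ whose vector field is tangent to $\tilde{\mathcal Y}$. The tangent elements form a $\Gamma$-stable subspace, so they exhaust $\fg$. This contradicts $\dim\Fl\geq2$.

So $\mathcal Y=\tilde{\mathcal Y}/\Lambda$ is a hyperbolic orbifold, and the period map induces a non constant map of orbifolds $C\to\mathcal Y$. By the big Picard theorem each puncture of $C$ goes to a point or a cusp of $\mathcal Y$. Hence $\mathcal Y$ has finite type and the map has a finite degree $d$. The Schwarz--Pick lemma gives $d\,|\chi(\mathcal Y)|\leq\chi$. As $|\chi(\mathcal Y)|\geq\frac1{42}$, we get $d\leq42\chi$. Each cusp or orbifold point contributes at least $\frac12$ to $2-\chi(\mathcal Y)$, so there are at most $2\chi+4$ of them. A non trivial local monodromy on $C$ is conjugate to the $e$th power of the local monodromy at one of these points, where $e\leq d$ is a ramification index.
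\Endproof

\subsection{Functional transcendence.}
We use the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo (\cite{BCFN} Thm.\ A) in the following form.
\begin{quote}
Let $\mathbf G$ be semisimple, and let $\mathcal P\to B$ be a principal $\mathbf G$-bundle over a smooth complex variety, with a flat algebraic connection whose monodromy is Zariski dense. Let $V\subset\mathcal P$ be a subvariety, and let $\mathcal V$ be an irreducible analytic germ in the intersection of $V$ with a leaf. If $\dim V<\dim\mathcal V+\dim\mathbf G$, then the image of $\mathcal V$ is not Zariski dense in $B$.
\end{quote}

\begin{lem}\label{lem: AS}
Let $J$ be a set of $n$ indices such that the $\cG^{(j)}$, $j\in J$, are pairwise non isogenous. For $j\in J$ let $z_j$ be a non constant $\CC_p[[\tau]]$-point of $\sigma^jS'$, lying in the domain of a frame, and let $\mathbf Y_j\in G(\CC_p[[\tau]])$ be a fundamental solution of $\cM^{(j)}$ along $z_j$. Then $(\mathbf Y_j^{-1}\Fil(\mu_j))_{j\in J}$ lies in no closed subvariety $\cW$ of $\prod_{j\in J}\Fl_{\mu_j}$ of codimension $\geq n$.
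\end{lem}

\proof
The statement is algebraic, so we may identify $\CC_p$ with $\CC$ over $\Qb$. Let $B$ be a resolution of the Zariski closure of the arc $(z_j)_{j\in J}$ in the product of the domains of the frames. The arc lifts to a Zariski dense arc in $B$. Pull the connections back to $\mathcal P=B\times G^J$.

The algebraic monodromy group maps onto each factor, since the projections of $B$ are dominant. Suppose it is not $G^J$. By Goursat's lemma, its image in some product of two factors is the graph of an isomorphism. Restriction to a general curve in $B$ then gives an isogeny, which is excluded.

Suppose now that $\cW$ exists. Let $V\subset\mathcal P$ be defined by $(g_j^{-1}\Fil(\mu_j))_j\in\cW$. Then $\dim V\leq\dim B+\dim G^J-n\leq\dim G^J$. The formal arc $(z_j,\mathbf Y_j)_j$ lies in $V$ and in a leaf, hence in the completion of an irreducible analytic germ $\mathcal V$ of their intersection. We have $\dim\mathcal V\geq1$, and the image of $\mathcal V$ is Zariski dense in $B$. This contradicts the Ax--Schanuel theorem.
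\Endproof

\subsection{The equations on an affinoid.}
We can now combine the results above.

\medskip
\noindent{\bf Proof of Thm.\ \ref{thm: finite}:}
Put $h:=n\beta$. By Dirichlet's theorem, choose a prime $p\gg0$ of order $\geq h\cdot n!$ modulo $m$.

\textbf{(i)} {\sl Choice of the twists.} Let $\mathcal E$ be the set of eigenvalues in the statement. Its stabilizer in $(\ZZ/m)^\times$ acts faithfully on $\mathcal E$, so it has order at most $n!$. Hence the sets $\mathcal E^{p^{-j}}$, $0\leq j<h$, are distinct. By Lem.\ \ref{lem: twists}, $\cG^{(j)}$ extends to $\sigma^jS_0$ and has a local monodromy with eigenvalues $\mathcal E^{p^{-j}}$. By Lem.\ \ref{lem: isogeny}, an isogeny class contains at most $\beta$ of these $h$ local systems. So there is a set $J\subset\{0,\dots,h-1\}$ of $n$ indices as in Lem.\ \ref{lem: AS}.

\textbf{(ii)} {\sl The algebraic condition.} For a nilpotent $N\in\fg\otimes\CC_p$, let $\cW_N$ be the Zariski closure of
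\begin{equation*}
\bigcup_\fk\ \prod_{j\in J}Z_{\mu_j}(\fk)\ \subset\ \prod_{j\in J}\Fl_{\mu_j},
\end{equation*}
where $\fk$ runs through the proper reductive subalgebras stable under $\ad N$. By Lem.\ \ref{lem: codim} and Lem.\ \ref{lem: twists},
\begin{equation*}
{\rm codim}\,\cW_N\geq2n-\dim G=n .
\end{equation*}
The variety $\cW_N$ is stable under the group $\exp(\CC_pN)$ acting on any single factor. The variety $\cW_0$ is stable under the diagonal action of $G$.

Suppose that $S'$ has infinitely many exceptional points. Then infinitely many of them reduce into one chart of $S'$, or infinitely many lie in the disc of one cusp. In each case we construct an affinoid $\mathcal T\subset\prod_{j<h}\sigma^j\bar S'$, with projections $z_j$, and a closed analytic subset $\mathcal Z\subset\mathcal T$ containing the corresponding tuples $(s,\sigma s,\dots,\sigma^{h-1}s)$. Let $c$ be as in Thm.\ \ref{thm: ramified}. We may assume $c>1/(p-1)$.

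\textbf{(iii)} {\sl A chart.} Let $F$ be the lift of Frobenius given by $x\mapsto x^p$. Let $\mathcal T$ consist of the tuples such that $z_0$ reduces into the chart, $z_{j+1}$ lies in the residue disc of $F(z_j)$, and
\begin{equation*}
v\big(x(z_{j+1})-x(z_j)^p\big)\geq c .
\end{equation*}
Since $x$ is \'etale, $\mathcal T$ is the product of an affinoid curve and a closed polydisc. It contains our tuples: by Thm.\ \ref{thm: ramified}, $x(s)$ is congruent modulo $p^c$ to an element of $W$, and $\sigma$ acts on $W/p$ as the $p$th power.

Parallel transport from $z_{j+1}$ to $F(z_j)$ converges on $\mathcal T$. Composing it with the Frobenius structure gives an analytic map $\Psi_j:\mathcal T\to\Aut(\fg)$. This map does not depend on the lift $F$. So, by Prop.\ \ref{prop: frobenius} (ii), over each residue disc
\begin{equation*}
\Psi_0\cdots\Psi_{j-1}=Y^{(0)}(z_0)\,\Theta_j\,Y^{(j)}(z_j)^{-1}.
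\end{equation*}
Define $\mathcal Z$ by $(\Psi_0\cdots\Psi_{j-1}\Fil(\mu_j))_{j\in J}\in\cW_0$. Over each residue disc this is the condition
\begin{equation}\label{eq: system}
\big(\Theta_j\,Y^{(j)}(z_j)^{-1}\,\Fil(\mu_j)\big)_{j\in J}\in\cW_{N^{(0)}},
\end{equation}
with $N^{(0)}=0$. Our tuples satisfy it by Cor.\ \ref{cor: equations}.

\textbf{(iv)} {\sl A cusp.} Let $\mathcal T$ be the closed polydisc given by $v(z)\geq c$ in each factor, and define $\mathcal Z$ by (\ref{eq: system}). It contains our tuples by Thm.\ \ref{thm: ramified} and Cor.\ \ref{cor: equations}. Here $Y^{(j)}$ need not be horizontal. But $\Theta_jN^{(j)}\Theta_j^{-1}=p^{-j}N^{(0)}$. So, by the invariance noted in (ii), condition (\ref{eq: system}) does not change if we replace $Y^{(j)}$ by a local fundamental solution $Y^{(j)}\exp(-N^{(j)}\log z)$ away from the cusp.

\textbf{(v)} {\sl Conclusion.} An affinoid algebra is noetherian, so some irreducible component $\mathcal Z_0$ of $\mathcal Z$ contains infinitely many of our tuples. As $s\mapsto\sigma^js$ is injective, no $z_j$ is constant on $\mathcal Z_0$. Choose a smooth point of the reduced space $\mathcal Z_0$ at which no $z_j$ is a cusp and no $dz_j$ vanishes. Along a formal arc through this point in a general direction, all $z_j$ are non constant. On this arc, (\ref{eq: system}) contradicts Lem.\ \ref{lem: AS}, applied to the translate of $\cW_{N^{(0)}}$ by $(\Theta_j^{-1})_{j\in J}$.
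\Endproof

\begin{rem}\label{rem: order 7}
The order $m$ enters only in step (i). For the local system of \cite{DS} the set of eigenvalues at $\infty$ is stable under $(\ZZ/7)^\times$, and by rigidity all Frobenius twists are isomorphic. Then $\mathcal Z$ may have components inside the diagonals $z_i=z_j$, and our argument does not exclude them.
\end{rem}

\section{Motives of type $G_2$, $F_4$ and $E_8$}

\subsection{The families of Dettweiler and Reiter.}
Consider the rigid local systems $\mathcal V$ of rank $7$ on $\PP^1\setminus\{0,1,\infty\}$ with monodromy group $G_2$ listed in \cite{DRK} Thm.\ 1.3.1, with roots of unity as eigenvalues. There are infinitely many of them. By \cite{DRK} Sect.\ 2.4, each is cut out of the cohomology of a smooth projective family by a motivated projector with cyclotomic coefficients. Let $M_s$ be the resulting motive at $s$.

\begin{cor}\label{cor: G2}
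For all but finitely many of these $\mathcal V$ the following holds. For all but finitely many $s\in\CC\setminus\{0,1\}$, a twist of $M_s$ by a rank one motive has motivic Galois group of type $G_2$.
\end{cor}

\proof
The monodromy of $\mathcal V$ at $1$ is unipotent and non trivial, so the adjoint local system satisfies (\dag). For each $m$, only finitely many $\mathcal V$ have a monodromy at $\infty$ whose semisimple part has order $m$. Since $G_2$ acts faithfully on its Lie algebra, Theorem II with $\chi=1$ applies to all but finitely many $\mathcal V$.

The motivic Galois group of $M_s$ normalizes $G_2$, so it lies in $G_2\times\mathbb G_{\rm m}$. If $s$ is not exceptional, the first projection is onto. The second projection defines a rank one motive, and we twist by its dual.
\Endproof

\subsection{Rigid $G$-local systems.}
Let $G$ be of type $G_2$, $F_4$ or $E_8$. Let $\mathcal R(G)$ be the set of conjugacy classes of triples in $G(\CC)$ with the following properties. The triple has product $1$ and generates a Zariski dense subgroup. Its members are quasi-unipotent and not all of finite order. The dimensions of their conjugacy classes add up to $2\dim G$.

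The corresponding local systems on $\PP^1\setminus\{0,1,\infty\}$ are cohomologically rigid. By F{\ae}rgeman's theorem \cite{Faergeman} they are motivic: over a dense open subset, the adjoint local system occurs in the cohomology of a smooth projective family. After spreading out and specializing, the family is defined over $\Qb$. The adjoint local system is then a simple factor in the sense of Sect.\ \ref{basic}.

\begin{cor}\label{cor: E8}
The set $\mathcal R(G)$ is infinite. For all but finitely many of its members, any such family has only finitely many exceptional points. After removing them, the identity component of the motivic Galois group of every complex fibre has $G$ as a quotient over $\CC$.
\end{cor}

\proof
There are finitely many triples of conjugacy classes whose semisimple parts have bounded order. Each carries finitely many members of $\mathcal R(G)$, since these are isolated points of a variety. So the finiteness statement follows from Theorem II, and the last statement is the definition of a non exceptional point.

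It remains to see that $\mathcal R(G)$ is infinite. It contains a triple $(g_0,g_1,g_\infty)$ consisting of an involution, a non trivial unipotent element and a regular unipotent element (\cite{DRK} for $G_2$, \cite{GLY} for $F_4$, \cite{Yun} and \cite{GM} for $E_8$). Let $C_0,C_1$ be the classes of $g_0,g_1$. The product map $C_0\times C_1\to G$ is a submersion at $(g_0,g_1)$, because this pair has no invariants in $\fg$. The pairs acting irreducibly on $\fg$ form an open neighbourhood of $(g_0,g_1)$. Each of them generates an infinite group, which is therefore Zariski dense. So the products of such pairs contain a dense open subset of $G$. This subset contains regular semisimple elements of arbitrarily large finite order. Their classes have the same dimension as that of $g_\infty$, so they give members of $\mathcal R(G)$.
\Endproof

\end{document}
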